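\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{prf}{\noindent{\it Proof}\ }{\hfill$\Box$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\A}{\mathsf A}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\lm}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\hx}{\hat x}
\newcommand{\hy}{\hat y}
\newcommand{\ol}{\omega_{\log}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator{\tr}{tr}
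\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Polyvector Fields as Symmetries of\\ Gromov--Witten Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a smooth projective variety or orbifold $X$, we show that each class in $H^q(X,\Lambda^sT_X)$ defines an infinitesimal symmetry of the WDVV equations which fixes the Gromov--Witten theory of $X$ in all genera, even at the level of cohomology classes on the moduli spaces of curves. We extend these symmetries to constraints on the partition function which represent the tensor product of $H^*(X,\Lambda^*T_X)$ with half of the Virasoro algebra. The constraints attached to the unit give the orbifold Virasoro conjecture of Jiang and Tseng. Semisimplicity is not assumed.
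\end{abstract}

\section{Introduction}

The genus zero Gromov--Witten invariants of a projective manifold $X$ are encoded by a solution of the WDVV equations, that is, by a Frobenius manifold \cite{D1}. These equations have many symmetries. Two discrete types were found by Dubrovin, and their action on tau functions and Virasoro constraints was determined by Xu and Zhang \cite{XZ} and by Liu, Xu and Zhang \cite{LXZ}. The continuous ones include a twisted loop algebra \cite{CKS,G1,G2}, which acts on partition functions of all genera by second order differential operators. Operators of this kind that annihilate a partition function carry much information: in the semisimple case the Virasoro operators determine the topological deformation of the principal hierarchy \cite{DZ}. One would therefore like to know which of them annihilate the partition function of a given $X$.

In this paper we attach an infinite sequence of such operators to every cohomology class of polyvector fields on $X$. We use the following data.
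\begin{enumerate}
\item $X$ is a connected smooth proper Deligne--Mumford stack over $\C$ of dimension $d$ with projective coarse space, and $\rho=c_1(T_X)$. The cohomology $H$ of the inertia stack $IX$ carries the orbifold Poincar\'e pairing $(\,,)$, with inverse tensor $\sum_c\phi_c\otimes\phi^c$. For a class $\phi$ of first Hodge degree $p$ on a component of $IX$ we put
\[\mu(\phi)=p+\age-\tfrac d2 .\]
When $X$ is a variety, $IX=X$ and the age is zero.
\item For $\al_i=\phi_i\psi^{m_i}\in H[\psi]$, the invariant $\langle\al_1,\dots,\al_n\rangle_{g,\beta}$ is the integral of $\prod\psi_i^{m_i}\ev_i^*\phi_i$ over the virtual class of the stack of twisted stable maps \cite{AGV}. The $\psi_i$ are the cotangent classes of the coarse curve. We write $\langle\al'\otimes\al'',\al_1,\dots,\al_n\rangle'_{g,\beta}$ for the sum of $\langle\al',\al'',\al_1,\dots,\al_n\rangle_{g-1,\beta}$ and of the products $\langle\al',\dots\rangle\langle\al'',\dots\rangle$ over all ordered splittings of $g$, $\beta$ and the markings. With $\mathbf t=\sum t_m\psi^m$, the partition function is
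\[Z=\exp\sum_{g,n,\beta}\frac{\hbar^{g-1}\mathsf q^\beta}{n!}\langle\mathbf t,\dots,\mathbf t\rangle_{g,\beta}.\]
\item A class $\ka\in H^q(X,\Lambda^sT_X)$ restricts to $IX$ through the projection $T_X|_{IX}\to T_{IX}$. It acts on $H$ by the contraction $\iota_\ka$, of Hodge bidegree $(-s,q)$. These classes span the algebra $HT(X)=H^*(X,\Lambda^*T_X)$.
\end{enumerate}
Koszul signs are understood throughout, and $\ka$ has parity $q+s$.

Our first theorem says that the element $\psi^{s-1}\iota_\ka$ of the loop algebra fixes the Gromov--Witten classes.

\begin{thm}\label{thm1}
Let $\ka\in H^q(X,\Lambda^sT_X)$ with $s\ge1$, and let $2g-2+n>0$. Then
\begin{multline}\label{sym}
\sum_{i=1}^n\langle\al_1,\dots,\psi^{s-1}\iota_\ka\al_i,\dots,\al_n\rangle_{g,\beta}\\
=\frac12\sum_{a+b=s-2}\sum_c(-1)^b
\langle\psi^a\iota_\ka\phi_c\otimes\psi^b\phi^c,\al_1,\dots,\al_n\rangle'_{g,\beta}.
\end{multline}
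This identity remains true when all the integrands are multiplied by the pullback of an arbitrary class in $H^*(\Mbar_{g,n})$.
\end{thm}

These symmetries are the lowest members of a larger family. For $s\ge0$ and $k\ge-1$ define $\ell=\ell_k(\ka)$ on $H[\psi,\psi^{-1}]$ by
\begin{equation}\label{ell}
\ell(\phi\psi^m)=\psi^{m+s-1}\prod_{j=0}^k\Big(\rho+\big(\mu(\phi)+m+\tfrac12+j\big)\psi\Big)\,\iota_\ka\phi .
\end{equation}
Let $[\ ]_+$ discard the negative powers of $\psi$, and put
\[W=\sum_{b\ge0}\sum_c(-1)^{b+1}[\ell(\phi_c\psi^{-b-1})]_+\otimes\phi^c\psi^b .\]
The quantization of $\ell$ is the operator
\begin{equation}\label{Lk}
L_k(\ka)=\p_{[\ell(\mathbf t-\psi)]_+}+\frac\hbar2\,\p_W+\frac{\delta_{s,0}}{2\hbar}\,(\rho^{k+1}\ka\,t_0,t_0)+c .
\end{equation}
Here $\p_{\al}$ is the derivative in the direction $\al\in H[\psi]$ and $\p_{\al\otimes\al'}=\p_\al\p_{\al'}$. The constant $c$ equals $\frac\ka4\str(\frac14-\mu^2)$ if $k=q=s=0$, and is zero otherwise.

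\begin{thm}\label{thm2}
For all $\ka\in HT(X)$ and $k\ge-1$ we have $L_k(\ka)Z=0$.
\end{thm}

By Lemma \ref{lift} below, $\ell_k(\ka)$ is the product of the commuting operators $\psi^s\iota_\ka$ and $\ell_k(1)$. So the constraints represent the Lie superalgebra $HT(X)\otimes\C[u]\p_u$.

Parts of these statements have been studied before. For $\ka\in H^1(X,T_X)$, Theorem \ref{thm1} is the infinitesimal form of deformation invariance. For a curve and $\ka\in H^1(X,\cO_X)$, the $L_k(\ka)$ are among the odd operators of Okounkov and Pandharipande \cite{OP}. For general $\ka$ we know of no earlier formulation. For $\ka=1$, Theorem \ref{thm2} was conjectured for varieties by Eguchi, Hori, Xiong and Katz \cite{EHX,Ge}, and for orbifolds by Jiang and Tseng \cite{JT}. The cases in the literature include the point \cite{Ko}, genus zero \cite{LT}, curves \cite{OP}, classifying stacks \cite{JK}, semisimple targets \cite{G1,Te}, and toric bundles over a base that satisfies the constraints \cite{CGT}. Recent work treats ambient genus one invariants of Fano complete intersections \cite{GZZ}, complete intersections and projectivizations in all genera \cite{OA}, and orbifold curves \cite{HJ}. Our proof uses none of these cases.

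We regard Hodge cohomology classes as functions on the shifted tangent complex, as in \cite{BN}. For stable maps this complex consists of vector fields on the curve together with variations of the map. We allow these to have a pole at a moving point $z$ and a zero at an infinitely near point $w$, and then apply the residue theorem in $z$. The use of residues at the zeros of a vector field goes back to Bott and to Carrell and Lieberman \cite{CL}. That Virasoro constraints should come from contact terms at markings and nodes is an idea of E.~and H.~Verlinde \cite{VV}. The function \eqref{F} was suggested by the discrete states of the $c=1$ string \cite{Wi}.

The paper is organized as follows. Sec.~\ref{sec2} expresses virtual integrals in Hodge cohomology. Sec.~\ref{sec3} constructs the twisted tangent complex, and Sec.~\ref{sec4} proves a residue identity for it. In Sec.~\ref{sec5} we evaluate the terms of this identity and obtain both theorems. The last section gives two consequences.

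\section{Virtual classes in Hodge cohomology}\label{sec2}

Stacks may be derived, and all functors are derived. For a complex $E$ of $\cO$-modules put
\[\A(E)=\Sym(E[1])=\bigoplus_p\A^p(E),\qquad \A^p(E)=\Lambda^pE[p].\]
The Hodge cohomology of $Y$ is $H^*(Y,\A(\LL_Y))$. Call $E$ \emph{admissible} if it is perfect of Tor-amplitude $[-1,0]$. A morphism $\varphi$ is quasi-smooth if $\LL_\varphi$ is admissible.

We use Grothendieck duality in the following form (see \cite[Ch.~9, \S7]{GR} and \cite[App.~B]{HL}). A quasi-smooth morphism $\varphi$ has relative dualizing complex $\det\LL_\varphi[\operatorname{rk}\LL_\varphi]$, and has a trace map $\Tr$ if it is proper. Both are compatible with composition and base change.

Let $E'\to E\to E''$ be a cofibre sequence with $E''$ admissible of rank $e$. Then $\A(E)=\A(E')\otimes_{\Sym E''}\cO$. Duality for the zero section of $\Spec\Sym E''$ gives a $\Sym E''$-linear map $\cO\to\Sym E''\otimes\det E''[e]$. By extension of scalars we get the \emph{transfer}
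\begin{equation}\label{transfer}
\tr_{E/E'}:\A^{p+e}(E)\longrightarrow\A^p(E')\otimes\det E''[e].
\end{equation}
It is $\A(E')$-linear, and it commutes with pullback and with pushout along any map $E'\to E'_1$. For a short exact sequence of complexes of vector bundles in degrees $-1,0$, it acts on $\Lambda^{p+e}E^0$ as follows: multiply by the images in $E^0$ of a lifted basis of $(E'')^{-1}$, and take the coefficient of $\det(E'')^0$.

\begin{lem}\label{trans}
Let $U$ be a vector bundle, and let $U\to E'$ and $E'\to E$ have admissible cones. Then $\tr_{E/U}=\tr_{E'/U}\circ\tr_{E/E'}$.
\end{lem}
\begin{prf}
Such data are classified by a smooth, hence underived, higher stack, covered by affine spaces of block triangular matrices. It suffices to work there. Up to a shift, both sides are maps from a complex in degrees $\le0$ to a vector bundle. So they can be compared locally on $H^0$, where they agree by the above rule.
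\end{prf}

Let $i:Y'\to Y$ be finite, unramified and quasi-smooth, with conormal bundle $\mathsf N^*$ of rank $c$. Suppose that $E$ is a complex on $Y$, and that a cofibre sequence $\mathsf N^*\to i^*E\to E_{Y'}$ is given. The transfer for $i^*E\to E_{Y'}$ followed by the trace of $i$ is an $\A(E)$-linear Gysin map
\begin{equation}\label{gysin}
i_*:H^*(Y',\A^p(E_{Y'}))\longrightarrow H^*(Y,\A^{p+c}(E)).
\end{equation}
It is natural in $E$, and it allows coefficients in a line bundle on $Y$. If $U\to E$ has admissible cone, Lemma \ref{trans} gives
\begin{equation}\label{proj}
\tr_{E/U}\circ\, i_*=\Tr_i\circ\tr_{E_{Y'}/U}.
\end{equation}

For $Y$ proper and quasi-smooth put $\int_Y=\Tr\circ\tr_{\LL_Y/0}$. The universal signs and powers of $2\pi\sqrt{-1}$ are normalized so that on smooth stacks $i_*$ and $\int$ are the usual Gysin map and integral. With $E=\LL_Y$, formula \eqref{proj} gives $\int_Yi_*\al=\int_{Y'}\al$. If $Y'$ is the derived zero locus of a section of a vector bundle, then $i_*1$ is its top Chern class, by base change from $BGL_c\subset[\mathbb A^c/GL_c]$.

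\begin{prop}\label{compare}
Let $Y$ be a proper quasi-smooth Deligne--Mumford stack with a closed immersion into a smooth algebraic stack $A$. If $\al$ is a product of Chern classes and of classes pulled back from smooth proper Deligne--Mumford stacks, then $\int_Y\al=\int_{[Y]^{\rm vir}}\al$.
\end{prop}
\begin{prf}
We adapt a deformation argument of Lowrey and Sch\"urg \cite{LS}. After shrinking, $A$ is Deligne--Mumford of finite type. Let $\mathsf N$ be the normal bundle of $Y$, of rank $c$. The derived blow-up $\widehat A$ of $A\times\PP^1$ along $Y\times0$ has exceptional divisor $\PP(\mathsf N\oplus\cO)$. It contains $Y\times\PP^1$ as a quasi-smooth closed substack, which meets the fibre over $0$ in the zero section of $\mathsf N$ \cite{KR}.

Choose a principalization $A'\to A\times\PP^1$ of the ideal of $Y\times0$. It maps to $\widehat A$, and the exceptional divisor pulls back to a divisor $Y'=\sum n_jY_j$ with smooth proper components. The derived fibre product $Y''=A'\times_{\widehat A}(Y\times\PP^1)$ is proper and quasi-smooth. Its fibre over $\infty$ is $Y$. Its fibre over $0$ is the zero locus on $Y'$ of the canonical section of the universal quotient bundle $\mathsf Q$. Both fibres are zero loci of sections of $\cO_{\PP^1}(1)$, so
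\[\int_Y\al=\int_{Y'}c_c(\mathsf Q)\,\al=\sum n_j\int_{Y_j}c_c(\mathsf Q)\,\al .\]
For the second equality, note that on a divisor $\{u=0\}$ the transfer sends a form $\al$ to the residue of $\al\,du/u$, and $du/u$ is additive in $u$.

On $Y_j$ the integral is the topological one. The cycle $\sum n_j[Y_j]$ pushes forward to the projective completion of the normal cone of the truncation of $Y$. The cap product of that cycle with $c_c(\mathsf Q)$ pushes forward to $[Y]^{\rm vir}$ \cite{BF}.
\end{prf}

The proposition applies to the derived stacks of twisted stable maps, which carry the usual virtual classes (see \cite{STV,AGV}), and to their universal curves. Indeed $X$ is locally closed in a linear quotient stack $[\mathbb A^b/G]$ \cite{Kr}, and we may assume that a character of $G$ induces a polarization. So the stack of stable maps is locally closed in the total space of a complex $\pi_*\mathcal V$ over the smooth stack of twisted curves with a $G$-bundle. Over a quasi-compact open part on which the curves are polarized, $\pi_*\mathcal V$ has a two-term resolution. The total space of its first term provides $A$.

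\section{The twisted tangent complex}\label{sec3}

Fix $k\ge-1$, $s\ge0$, and $g,n,\beta$ with $\beta\ne0$ or $2g-2+n>0$. Let $M$ be the derived stack of twisted stable maps, with universal curve $\pi:C\to M$ and map $f:C\to X$. Let $D=\sum D_i$ be the marked gerbes and $N\subset C$ the locus of nodes. Put $V=f^*T_X$ and $\ol=\omega_\pi(D)$, and let $T_\pi$ be the dual of the perfect complex $\Omega_\pi$. Deformation theory gives
\begin{equation}\label{tangent}
T_M=\pi_*\cT[1],\qquad \cT=\fib\big(T_\pi(-D)\to V\big).
\end{equation}
The same construction for the composite $C\to X\to B\mathbb G_m$ defined by $\det T_X$ gives the complex $\cA$ of first order differential operators on $\det V$ with symbol in $T_\pi(-D)$. If $0\to\cO_X\to Q\to T_X\to0$ is the Atiyah extension of $\det T_X$, there is a cofibre sequence
\begin{equation}\label{QTA}
f^*Q[-1]\longrightarrow\cT\longrightarrow\cA .
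\end{equation}

The p$(C,V)$ is pulled back from the smooth algebraic stack $\mathfrak S$ of twisted prestable curves \cite{Ol} with a vector bundle of rank $d$. Objects that do not involve $f$ are constructed over $\mathfrak S$ and then pulled back to $M$ under the same name. Over $\mathfrak S$, both $C$ and $N$ are smooth, and $N$ has codimension two. When convenient we push complexes forward to the coarse curve, which is an exact operation.

A \emph{chart} of $C$ consists of \'etale coordinates of one of the following kinds, together with a frame $l$ of $\det V$ which is an eigenvector for the isotropy group $\boldsymbol\mu_r$.
\begin{itemize}
\item At a node: $\hx,\hy$ of weights $1,-1$, with $\hx\hy=\sigma$ a function on the base.
\item At a marking: $\hx$ of weight $1$, vanishing on the marking.
\item At any other point, called ordinary: an invertible $\hx$, with $r=1$.
\end{itemize}
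Put $x=\hx^r$ and $y=\hy^r$. Let $\p$ be the vector field dual to the generator $dx/x$ of $\ol$.

Let $B$ be the logarithmic neighbourhood of order $k+1$ of the diagonal of $C$. It parametrizes pairs of infinitely near points $z,w$ of the curve. In a chart,
\[B=C\times\Spec\C[\lm]/(\lm-1)^{k+2},\qquad \hx_w=\lm^{1/r}\hx_z,\quad \hy_w=\lm^{-1/r}\hy_z,\]
where $z$ is the first projection and subscripts denote values. The sheaf $\omega_{B/C}$ is generated by $d\lm/(\lm-1)^{k+2}$.

On the curve over $B$ consider, near $z$, the functions
\begin{equation}\label{h}
h=\frac{x-x_w}{x-x_z}=\lm\,\frac{y-y_w}{y-y_z},\qquad
h_\zeta=h\,\frac{\zeta\hx_w}{\zeta\hx_w-\hx}=h\,\frac{\hy}{\hy-\zeta^{-1}\hy_w},
\end{equation}
where $\zeta^r=1$ and the second expressions apply at a node. They are regular off the graph of $z$, and $h$ is invertible there. Let $\xi\subset\cK$ be the sheaves of meromorphic functions that equal $\cO$ off this graph and are generated near it by $h$, respectively by $h$ and the $h_\zeta$.

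Where $z$ is ordinary, $\xi=\cO(z-w)$ and $\cK=\cO(z)$. Thus generators from different charts are related by functions that are regular outside codimension two. Since the total space over $\mathfrak S$ is Cohen--Macaulay, $\xi$ and $\cK$ do not depend on the chart. The negative of the residue at $w$ gives an exact sequence
\begin{equation}\label{K}
0\longrightarrow\xi\longrightarrow\cK\stackrel{\eta}{\longrightarrow}w_*w^*(\xi\otimes\ol^{-1})\longrightarrow0 .
\end{equation}
In the frame $h\p$, the element $\frac1r\sum\eta_\zeta h_\zeta$ maps to $\eta=(\eta_\zeta)$. We put $\bar\eta=\frac1r\sum\eta_\zeta$. By \eqref{K}, $\cK$ is flat over $B$.

Let $\tilde N\to N$ be the double cover that orders the branches of the node. Denote by $B_i$ and $B_N$ the pullbacks of $B$ to $D_i$ and $\tilde N$. On both of them $\lm$ and $h$ are independent of the chart, if $x$ is the coordinate on the first branch. The following facts are read off from \eqref{h}.
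\begin{enumerate}
\item[(a)] Restriction of functions gives a regular map $\cK\to\cO_{D_i}$. Near $D_i$ it sends $h$ and the $h_\zeta$ to $\lm$.
\item[(b)] Over $B_i$ we have $h=1$ and $h_\zeta=0$ off the marking. Hence $\xi=\cO$ and $\cK=\cO\oplus w_*\cO$. The map (a) for this marking is $(\varphi,\eta)\mapsto\lm(\varphi|_{D_i}+\bar\eta)$.
\item[(c)] Over $B_N$ let $\nu:\tilde C\to C$ be the normalization at $z$, with preimages $z_1,z_2$. On the two branches $h=(1,\lm)$ and $h_\zeta=(0,\lm)$. Hence $\cK$ is the subsheaf of $\nu_*\cO\oplus w_*\cO$ defined by
\begin{equation}\label{glue}
\varphi(z_1)+\bar\eta-\lm^{-1}\varphi(z_2)=0,
\end{equation}
and $\xi$ is its part with $\eta=0$.
\end{enumerate}

The \emph{twisted tangent complex} $\cT^\sharp$ is the pushout of
\[\cT\otimes\xi\longleftarrow f^*Q[-1]\otimes\xi\longrightarrow f^*Q[-1]\otimes\cK .\]
This construction is functorial in the pair $\xi\to\cK$. By \eqref{QTA}, $\cT^\sharp$ maps to $\cA\otimes\xi$. On $B$ we put
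\[E=(\pi_*(\cA\otimes\xi)[1])^\vee,\qquad \LL^\sharp=(\pi_*\cT^\sharp[1])^\vee,\qquad \LL^\xi=(\pi_*(\cT\otimes\xi)[1])^\vee .\]
There is a map $E\to\LL^\sharp$, and \eqref{K} gives a cofibre sequence
\[U\longrightarrow\LL^\sharp\longrightarrow\LL^\xi,\qquad U=w^*(f^*Q\otimes\xi\otimes\ol^{-1})^\vee .\]
At $\lm=1$ we have $\LL^\xi=\pi^*\LL_M$. Since $\lm-1$ is nilpotent, $\LL^\xi$ is admissible.

Evaluation of the symbol at $z$ defines an extension
\begin{equation}\label{plus}
E\longrightarrow E_+\longrightarrow z^*(\Omega_\pi\otimes\xi^{-1}),
\end{equation}
with pushouts $\LL^\sharp_+$ and $\LL^\xi_+$. At $\lm=1$ the latter is $\LL_C$.

We need Gysin maps \eqref{gysin} for these extensions along $\jmath_i:B_i\to B$ and $\jmath:B_N\to B$. Trivialize $z^*\xi$ by $h$. Over $B_i$ the symbol vanishes at $z$, so \eqref{plus} splits and gives the required sequence $\mathsf N^*\to E_+\to E$. Over $B_N$ the fibre of $T_\pi(-D)\to z_*z^*T_\pi$ is an extension of $z_*\mathsf N[-1]$ by $\nu_*T_{\tilde C}(-D-z_1-z_2)$. This gives $\mathsf N^*\to E_+\to E_N$, where $E_N$ is defined like $E$ with $\nu_*T_{\tilde C}(-D-z_1-z_2)$ in place of $T_\pi(-D)$. We define $\LL_N^\sharp$ in the same way. For $\LL^\xi_+$ at $\lm=1$ these are the conormal sequences of $D_i$ and $\tilde N$ in $C$.

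It remains to compute determinants. Put
\[\cG=\ol^{-1}\oplus V[-1],\qquad \cD=\det\pi_*(\cG\otimes\xi)\otimes(\det\pi_*\cG)^{-1}.\]
The cone of $\ol^{-1}\to T_\pi(-D)$ is a shifted line bundle on $N$. Its direct image is torsion over $\mathfrak S$, so its determinant is unchanged by twisting, and any trivialization of $\xi$ at the nodes gives the same identification. Hence
\begin{equation}\label{det}
\det\LL^\xi_+=\det\LL_C\otimes\cD\otimes z^*\xi^{-1}.
\end{equation}
Where $z$ is ordinary, the inclusions $\cO\subset\cO(z)\supset\xi$ give
\begin{equation}\label{D}
\cD=z^*\det\cG\otimes w^*\det\cG^{-1}\otimes\big(z^*\cO(z)\otimes w^*\cO(z)^{-1}\big)^{1-d}.
\end{equation}
In a chart let $\delta$ be the generator of \eqref{D} made from the frames $\p\otimes l^{-1}$ of $\det\cG$ and $(x-x_z)^{-1}$ of $\cO(z)$.

\begin{lem}\label{delta}
The section $\delta$ extends to a generator on the whole chart, with the following values.

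i) On $B_i$, where $\xi=\cO$, we have $\delta=\lm^{-\age}$, with the age of $V$ at $D_i$.

ii) On $B_N$ trivialize $\cD$ by the normalization sequence, using the section $1$ of $\nu^*\xi$ and the frame $h$ at the node. Then $\delta=\lm^{1-d_0-\age}$, where the age is taken at $z_1$ and $d_0$ is the rank of the invariant part of $V$ at the node.
\end{lem}
\begin{prf}
Near a marking, \eqref{D} holds on the coarse curve for the direct image of $V$, whose determinant has the frame $x^{\age}l$. The generator made from this frame is $\lm^{\age}\delta$. It equals $1$ on $B_i$, where $w=z$. This gives i).

Near a node we have $(x-x_z)^{-1}=-(y/x_z)(y-y_z)^{-1}$. So $\delta$ is $\lm^{1-d}$ times the generator defined by the coordinate $y$. It therefore extends to the complement of $N$, and across $N$ by codimension.

Now restrict to $\hy_z=0$, where the node persists and $z$ lies on the first branch. For $\hx_z\ne0$, the normalization sequence expresses $\delta$ through the corresponding generator for $\tilde C$ and the frame $1=h/\lm$ of $\xi$ at the node. The invariant part of $\cG$ at the node has rank $1-d_0$, so passing to the frame $h$ produces the factor $\lm^{1-d_0}$. Setting $\hx_z=0$ and applying i) to $\tilde C$ gives ii).
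\end{prf}

We shall take coefficients in the line bundle
\begin{equation}\label{L}
\cL=\cD^{-1}\otimes z^*\xi\otimes w^*(\xi\otimes\ol^{-1})^s\otimes\omega_{B/C}.
\end{equation}
In a chart it has the generator
\[\mathbf e=\delta^{-1}\otimes z^*h\otimes w^*(h\p)^s\otimes\frac{d\lm}{\lm(\lm-1)^{k+2}} .\]

\section{The residue identity}\label{sec4}

In this section we work over $\mathfrak S$, on the lisse-\'etale site of $B$. We first replace $\A(E)$ by an ordinary sheaf of algebras.

For a relative effective Cartier divisor $\Sigma$ of the coarse curve, defined locally on $B$, replace $\cA\otimes\xi$ by its restriction to $\Sigma$ in the definition of $E$. Let $E^{\rm loc}$ be the sheafified colimit over $\Sigma$. It maps to $E$. The extension \eqref{plus} and the sequences that define $\jmath_{i*}$ and $\jmath_*$ make sense for it, since they only involve a neighbourhood of $z$. Put
\[\cR=\A(E^{\rm loc}),\qquad \cR_+=\A(E^{\rm loc}_+).\]

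In a chart write a section of $\cA\otimes\xi$ as $h(\gm\p+a)$. At a node write it as
\begin{equation}\label{nodal}
h(\gm_1\,x\p_x+\gm_2\,y\p_y+a),\qquad \gm_1+\gm_2\ \text{a function on the base}.
\end{equation}
Then $\gm=\gm_1$ where $x\neq0$ and $\gm=-\gm_2$ where $y\ne0$. For $j\ge1$ the derivative $\p^j\gm=\p^j\gm_1$ is defined everywhere. The values at $z$ of these functions are linear elements of $\cR$, which we denote by the same symbols.

\begin{lem}\label{local}
i) $\cR$ and $\cR_+=\cR/I$ are concentrated in degree zero, and $\cR$ has no sections supported over $N$. The ideal $I$ is $(\hx_z\gm_1,\hy_z\gm_2)$ in a nodal chart and $(\hx_z\gm)$ in the other charts.

ii) The transfer of \eqref{plus} is the connecting map $\cR_+\to I[1]$ followed by an $\cR$-linear map $\theta:I\to\cR\otimes z^*(\omega_\pi\otimes\xi^{-1})$. Off $N$, $\theta$ is multiplication by $(h\gm)^{-1}dx/x$.

iii) At $\lm=1$, the elements $a$ and $\p\gm$ are global sections of $\cR_+$ which represent $c_1(V)$ and $c_1(\ol)$.

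iv) In a chart, $\jmath_{i*}$ is multiplication by $-\gm/r$, and each of the two sheets of $\jmath$ contributes multiplication by $\gm_1\gm_2/r^2$.
\end{lem}
\begin{prf}
i) The operators with symbol in $\ol^{-1}$ form a vector bundle on the coarse curve. Its contribution to $E^{\rm loc}[1]$ is locally an increasing union of vector bundles, each a subbundle of the next. The value of the symbol at $z$ is part of a basis.

Near a node, $T_\pi=[\cO\p_{\hx}\oplus\cO\p_{\hy}\to\cO]$ has $H^0=\ol^{-1}$ and $H^1=\cO_B/(\sigma)$. So \eqref{nodal} defines an $\cO_B$-linear quasi-isomorphism
\[\ol^{-1}\oplus[\cO_B\stackrel{\sigma}{\longrightarrow}\cO_B]\longrightarrow T_\pi,\]
in which $e=\gm_1+\gm_2$ is the coordinate of the second summand. That summand is unchanged in the limit over $\Sigma$. Indeed, when $\Sigma$ contains the locus of nodes, the extra Tor term is killed on passing to $2\Sigma$.

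Thus $\cR$ is locally an increasing union of the Koszul algebras of sequences $\sigma_1e_1,\sigma_2e_2,\dots$ in polynomial rings over $\cO_B$, with one term for each node. These sequences are regular because the family is versal. For the node near $z$ we have $\sigma=\hx_z\hy_z$, so no component of the resulting complete intersection lies over $N$. Passing to $E_+^{\rm loc}$ replaces the relation $\hx_z\hy_z(\gm_1+\gm_2)$ by $\hx_z\gm_1$ and $\hy_z\gm_2$. In the other charts it adds the relation $\hx_z\gm$. The sequences remain regular.

ii) The algebra $\Sym z^*(\Omega_\pi\otimes\xi^{-1})$ is an ordinary sheaf. At a node it has generators $v_1,v_2$ with $\hy_zv_1+\hx_zv_2=0$. The rule $v_1\mapsto d\hx$, $v_2\mapsto d\hy$, which is the natural map $\Omega_\pi\to\omega_\pi$, extends linearly to the augmentation ideal. The resulting extension class and the duality map defining \eqref{transfer} are sections of the same line bundle $\mathcal Ext^1$. They agree off $N$, where both are the Koszul class, and hence everywhere. Extension of scalars to $\cR$ gives the claim.

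iii) A change of chart alters $a$ and $\p\gm$ by the value at $z$ of the logarithmic derivative of a unit along the symbol. This value lies in $I$.

The first Chern class of a line bundle is the differential of its classifying map to $B\mathbb G_m$. As a function on the shifted tangent complex, it is the scalar by which an infinitesimal automorphism acts on the fibre. (The opposite sign convention would multiply all terms of \eqref{P} below by the same sign.) Off $N$, an operator whose symbol vanishes at $z$ acts on $l$ by $a$ and on $dx/x$ by $\p\gm$. The equality of classes extends across $N$, because $E_+$ has Tor-amplitude $[0,1]$ and so $H^1_N(C,E_+)=0$.

iv) In the frame $h$, the part $d\hx\mapsto\hx_z\gm/r$ of $E_+^{\rm loc}$ is the pullback of the cotangent complex of $[\mathbb A^1/\mathbb G_m]$. So $\jmath_{i*}1$ is the pullback of the class of the origin. This is the weight of $1/\hx$, namely $-\gm/r$. At a node the same argument applies to $[\mathbb A^1/\mathbb G_m]^2$. The sources of the Gysin maps are the quotients of $\cR_+$ by $(\hx_z)$ and by $(\hx_z,\hy_z)$, so linearity gives the claim.
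\end{prf}

Put $\varkappa=k+\frac{3-d}2$ and define, by expansion in powers of $\lm-1$,
\begin{equation}\label{F}
F=(k+1)!\;\gm(z)^{k+1}\,\gm(w)^s\Big(\frac{\lm\gm(w)}{\gm(z)}\Big)^{\varkappa}\exp\int_z^w\frac a\gm\,\frac{dx}x .
\end{equation}

\begin{lem}\label{Flem}
Modulo $(\lm-1)^{k+2}$, $F$ is a homogeneous polynomial of degree $k+s+1$ in the variables $\p^j\gm$, $\p^ja$, $j\ge0$. We have
\begin{equation}\label{G}
F|_{\gm=0}=(\lm-1)^{k+1}G,\qquad G=\delta_{s,0}\prod_{j=0}^k\Big(a+\big(\tfrac{3-d}2+j\big)\p\gm\Big).
\end{equation}
If the variables with $j\ge1$ are set to zero, $F$ becomes
\begin{equation}\label{F0}
F^0=(k+1)!\,\gm^{k+s+1}\lm^{\varkappa+a/\gm}.
\end{equation}
The product $F\mathbf e$ does not depend on the chart.
\end{lem}
\begin{prf}
Taylor's formula in the variable $\log x$ gives
\[F=(k+1)!\,\lm^\varkappa\sum_{j=0}^{k+1}\frac{(\log\lm)^j}{j!}\,\gm^{k+s+1-j}\,U_j,\]
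where $U_0=1$ and $U_{j+1}=\gm\,\p U_j+\big(a+(\varkappa+s-j)\p\gm\big)U_j$. This shows polynomiality, \eqref{G} and \eqref{F0}.

The last assertion is an identity between polynomials with coefficients regular on $B$. So we may check it where the curve is smooth and $z$ is ordinary. The factor $\gm(w)\,w^*(h\p)$ is the symbol at $w$. The exponential times $z^*l\otimes w^*l^{-1}$ is the parallel transport of the connection $\p+a/\gm$. Both are intrinsic.

Put $u=x\gm$, and let $\delta_0=\lm\delta$ be the generator made from $\p_x$ in place of $\p$. Omitting the frames $l$, what remains of $F\mathbf e/(k+1)!$ is
\[u(z)^{k+1}\Big(\frac{u(w)}{u(z)}\Big)^\varkappa\,\delta_0^{-1}\otimes z^*h\otimes\frac{dx_w}{(x_w-x_z)^{k+2}} .\]
For a new coordinate $\varphi(x)$ put
\[c_z=\varphi'(x_z),\qquad c_w=\varphi'(x_w),\qquad c=\frac{\varphi(x_w)-\varphi(x_z)}{x_w-x_z}.\]
Then $z^*h$ and $w^*h$ are multiplied by $c/c_z$ and $c_w/c$. The quantities $u(z)$, $u(w)$, $\delta_0$ and the last factor are multiplied respectively by
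\[\frac{c_z^2}{c},\qquad c,\qquad \frac{c_w}{c_z}\Big(\frac c{c_z}\Big)^{1-d},\qquad \frac{c_w}{c^{k+2}} .\]
The total factor is $(c/c_z)^{2\varkappa+d-2k-3}=1$.
\end{prf}

Regard $F$ and $F^0$ as polynomials in the single variable $\gm$, and denote their divided differences by square brackets. For $s=0$, the part of $\cL$ annihilated by $\lm-1$ is canonically $\cO_C$, with generator $(\lm-1)^{k+1}\mathbf e=d\lm/(\lm-1)$. So the following is a global section of $\cR_+\otimes\cL$:
\begin{equation}\label{P}
P=G\,\frac{d\lm}{\lm-1}-\sum_{i=1}^n\jmath_{i*}\big(r\,F^0[\gm,0]\,\mathbf e\big)+\frac12\,\jmath_*\big(r^2F^0[\gm_1,-\gm_2,0]\,\mathbf e\big).
\end{equation}

\begin{prop}\label{residue}
The transfer of $P$ vanishes in $H^1\big(B,\cR\otimes z^*(\omega_\pi\otimes\xi^{-1})\otimes\cL\big)$.
\end{prop}
\begin{prf}
By Lemma \ref{Flem}, $F\mathbf e$ is a section of $\cR\otimes\cL$ over the complement of $N$. In each chart we find a lift $\tilde P\in\cR\otimes\cL$ of $P$ such that $\theta(F\mathbf e-\tilde P)$ is defined off $N$ and extends regularly over $N$.

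In a chart without a node take $\tilde P=F\mathbf e$. Indeed $F=F(0)+\gm F[\gm,0]$. At an ordinary point $\gm\in I$. At a marking the variables $\p^j\gm,\p^ja$ with $j\ge1$ are divisible by $\hx_z$, so $\gm F[\gm,0]\equiv\gm F^0[\gm,0]$ modulo $I$. By \eqref{G} and Lemma \ref{local} iv), $\tilde P$ lifts $P$.

In a nodal chart take
\[\tilde P=\big(F(0)+\gm_1\gm_2\,F[\gm_1,-\gm_2,0]\big)\mathbf e .\]
This is the value at $0$ of the linear interpolation of $F\mathbf e$ between $\gm=\gm_1$ and $\gm=-\gm_2$. Exchanging the branches replaces $\gm,\gm_1,\gm_2$ by $-\lm\gm,\lm\gm_2,\lm\gm_1$ and rescales the other variables, so it leaves this value unchanged. The variables with $j\ge1$ lie in $(\hx_z,\hy_z)$, which annihilates $\gm_1\gm_2$ modulo $I$. Hence the two sheets contribute equally to \eqref{P}, and $\tilde P$ lifts $P$.

Off $N$ the variable $\gm$ takes one of the two interpolation values. In both cases
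\[F(\gm)\,\mathbf e-\tilde P=\gm\,F[\gm_1,-\gm_2]\,\mathbf e .\]
So $\theta(F\mathbf e-\tilde P)=F[\gm_1,-\gm_2]\,\mathbf e\,h^{-1}dx/x$, which is regular.

By Lemma \ref{local} ii), the transfer of $P$ is the class of the \v Cech cocycle $\theta(\tilde P-\tilde P')$. Off $N$ this cocycle is the coboundary of the regular cochain $\theta(F\mathbf e-\tilde P)$. The same holds everywhere, because $\cR$ has no sections supported over $N$.
\end{prf}

\section{Constraints on the partition function}\label{sec5}

The vanishing of the action of $c_1$ on polyvector fields in the next lemma is known (cf.\ \cite{DRW}).

\begin{lem}\label{lift}
Every $\ka\in H^q(X,\Lambda^sT_X)$ lifts to a class $\tilde\ka\in H^q(X,\Lambda^sQ)$, and $\iota_\ka$ commutes with $\rho$.
\end{lem}
\begin{prf}
A local volume form splits the sequence
\[0\to\Lambda^{s-1}T_X\to\Lambda^sQ\to\Lambda^sT_X\to0,\]
and it defines a divergence $\Lambda^sT_X\to\Lambda^{s-1}T_X$. Multiplying the form by $u$ changes each of them by contraction with $\pm d\log u$. A suitable combination is therefore a global $\C$-linear splitting.

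So the connecting map, which is contraction with $\rho$, vanishes on $\ka$. The commutator $[\iota_\ka,\rho]$ is contraction with the image of $\ka$ under this map. This also holds on $IX$, since the moving part of $\Omega_X|_{IX}$ has no cohomology.
\end{prf}

\begin{prop}\label{main}
If $\beta\ne0$ or $2g-2+n>0$, then for $\ell=\ell_k(\ka)$ we have
\begin{multline}\label{id}
\langle\ell(\psi),\al_1,\dots,\al_n\rangle_{g,\beta}\\
=\sum_{i=1}^n\langle\al_1,\dots,[\ell\al_i]_+,\dots,\al_n\rangle_{g,\beta}+\frac12\langle W,\al_1,\dots,\al_n\rangle'_{g,\beta}.
\end{multline}
For $k=-1$ and $2g-2+n>0$, any class from $\Mbar_{g,n}$ may be inserted.
\end{prop}
\begin{prf}
Let $\bar IX$ be the rigidified inertia stack, which has the same cohomology as $IX$. The cotangent line and the evaluation at the $i$-th marking define a map $M\to B\mathbb G_m\times\bar IX$. Its differential is given by restriction of $\cT$ to $D_i$. By (a) we also have a map $\cT^\sharp\to\cT|_{D_i}$. Using it in place of the differential, we obtain from $\al_i$ a class $\al_i^\sharp\in H^*(B,\A(\LL^\sharp))$.

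For a section $P'$ of $\cR_+\otimes\cL$, take its image in $H^0(B,\A(\LL_+^\sharp)\otimes\cL)$ over $M$ and put
\begin{equation}\label{Phi}
\Phi(P')=\Tr_B\Big\langle w^*f^*\tilde\ka,\ \tr_{\LL_+^\sharp/U}\big(P'\,\al_1^\sharp\cdots\al_n^\sharp\big)\Big\rangle .
\end{equation}
The bracket pairs $\tilde\ka$ with the component in $\A^s(U)$. By \eqref{det} and \eqref{L} it takes values in the dualizing complex of $B$, so the trace is defined.

By Lemma \ref{trans}, the transfer in \eqref{Phi} factors through $\tr_{\LL^\sharp_+/\LL^\sharp}$. The latter is linear over the classes $\al_i^\sharp$, and it kills $P$ by Proposition \ref{residue}. Hence
\begin{equation}\label{zero}
\Phi(P)=0 .
\end{equation}
We evaluate $\Phi$ on the three terms of \eqref{P}. We use \eqref{proj}, Proposition \ref{compare}, and the binomial formula
\begin{equation}\label{binom}
\operatorname*{Res}_{\lm=1}\ \lm^{m}F^0\,\frac{d\lm}{\lm(\lm-1)^{k+2}}=\gm^s\prod_{j=0}^k\Big(a+\big(m+\tfrac{1-d}2+j\big)\gm\Big),\qquad m\in\mathbb Q.
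\end{equation}

\emph{The first term} is present only for $s=0$, and only involves $\lm=1$. By Lemma \ref{local} iii) it contributes
\[\int_C f^*\ka\,\prod_{j=0}^k\Big(f^*\rho+\big(\tfrac{3-d}2+j\big)c_1(\ol)\Big)\,\pi^*(\al_1\cdots\al_n).\]
The stack $C$ with its virtual class is the stack of stable maps with one more untwisted marking \cite{AGV,Ts}. On it $c_1(\ol)=\psi_{n+1}$ vanishes on $D_i$, and $\pi^*\psi_i^m=\psi_i^m-r[D_i]\,\pi^*\psi_i^{m-1}$ for $m\ge1$. The map $D_i\to M$ is \'etale of degree $1/r$. Since $\ell(\psi)=0$ for $s\ge1$, the contribution is in all cases
\begin{equation}\label{t1}
\langle\ell(\psi),\al_1,\dots,\al_n\rangle-\delta_{s,0}\sum_i\langle\dots,[\psi^{-1}\rho^{k+1}\ka\,\al_i]_+,\dots\rangle .
\end{equation}

\emph{The term of the $i$-th marking} is an integral over $B_i$. By (b) we have $\LL^\sharp=\LL_M\oplus U$ there. The classes $\gm$, $a$ and $\al_j^\sharp$ for $j\ne i$ are the usual classes $\psi_i$, $\ev_i^*\rho$ and $\al_j$.

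The restriction of $\cT^\sharp$ to $D_i$ is the usual one, translated by $\bar\eta$ and multiplied by $\lm$. Here $\bar\eta$ is the image of $\eta\in Q$ in the invariant part $T_{IX}$ of $T_X$. Translating a form by $\bar\eta$ and pairing with $\tilde\ka$ is the contraction $\iota_\ka$. So, if $\phi_i$ has first Hodge degree $p_i$, the pairing with $\tilde\ka$ turns $\al_i^\sharp$ into $\lm^{m_i+p_i}\iota_\ka\al_i$.

By Lemma \ref{delta} i), the generator $\mathbf e$ contributes a further factor $\lm^{\age}$. Formula \eqref{binom} with $m=m_i+p_i+\age$ is the product in \eqref{ell} times $\psi^s$. So the contribution is
\begin{equation}\label{t2}
-\langle\dots,\ \ell\al_i-\delta_{s,0}\,\psi^{-1}\rho^{k+1}\ka\,\al_i,\ \dots\rangle .
\end{equation}

\emph{The nodal term} is an integral over $B_N$. Let $M'$ be the derived stack of stable maps from the normalized curves $\tilde C$, over which $\langle\ \rangle'$ is defined. Let $N'\to M'$ be the derived pullback of the diagonal of $\bar IX$ under the evaluations at $z_1,z_2$, the second composed with the inversion. Then $\tilde N$ is a $\boldsymbol\mu_r$-gerbe over $N'$. On truncations this is the gluing theorem of \cite[\S5]{AGV}, and the tangent complexes agree by the normalization sequence.

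By (c), $\LL_N^\sharp$ is the cone of the map
\[\Omega_{\bar IX}\longrightarrow\LL_{M'}\oplus U\]
dual to \eqref{glue}. The classes $\gm_1$, $\gm_2$, $a$ and $\al_j^\sharp$ come from the classes $\psi_{z_1}$, $\lm^{-1}\psi_{z_2}$, $\ev_{z_1}^*\rho$ and $\al_j$ on $M'$. The factor $\lm^{-1}$ appears because $h=\lm$ on the second branch. The map to $U$ factors through $\ev_{z_1}^*\Omega_{\bar IX}$. Since transfers commute with pushout, we may replace $U$ by this bundle, and $\tilde\ka$ by the restriction of $\ka$.

The exact sequences used here compare $\cT$ with $\nu_*\nu^*\cG$ through complexes supported at nodes, and at $z$ we have always trivialized $\xi$ by $h$. So the identification of determinants is that of Lemma \ref{delta} ii). The generator $\mathbf e$ thus contributes the factor $\lm^{d_0+\age-1}$, where $d_0$ is the dimension of the component of $IX$.

Now apply \eqref{proj} to $N'\to M'$. The Gysin image of $1$ is the pullback of the class of the diagonal, formed with the conormal map \eqref{glue}. That map is the usual one, followed by the translation by $\bar\eta$ on the first factor and multiplication by $\lm^{-1}$ on the second. The pairing of $\bar IX$ is $r$ times that of $IX$. So after pairing with $\ka$ this class is
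\[\frac1r\sum_c\lm^{-(d_0-p_c)}\,\iota_\ka\phi_c\otimes\phi^c,\]
where $p_c$ is the first Hodge degree of $\phi_c$. The gerbe $\tilde N\to N'$ gives another factor $1/r$, and the two cancel the $r^2$ in \eqref{P}.

Finally,
\[F^0[\gm_1,-\gm_2,0]=\sum_{b\ge0}\big[\gm_1^{-b-2}F^0(\gm_1)\big]_+(-\gm_2)^b .\]
In the term indexed by $b$ and $c$, the exponent to be used in \eqref{binom} is
\[m=(d_0+\age-1)-(d_0-p_c)-b=p_c+\age-b-1 .\]
By \eqref{ell}, the insertion at $z_1$ is then $[\ell(\phi_c\psi^{-b-1})]_+$, and that at $z_2$ is $(-1)^b\phi^c\psi^b$. So the contribution is
\begin{equation}\label{t3}
-\tfrac12\langle W,\al_1,\dots,\al_n\rangle' .
\end{equation}
Adding \eqref{t1}, the terms \eqref{t2} and \eqref{t3}, we see that \eqref{zero} is the identity \eqref{id}.

If $k=-1$, then $B=C$ and $\xi=\cO$, so $\cT^\sharp$ maps to $T_\pi(-D)$. Hence the pullback of the cotangent bundle of $\Mbar_{g,n}$ maps to $\LL^\sharp$. Every class on $\Mbar_{g,n}$ thus defines a class in $H^*(B,\A(\LL^\sharp))$, which can be inserted in \eqref{Phi} without affecting \eqref{zero}. By (b) and (c) it becomes the usual pullback in each of the three terms.
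\end{prf}

\noindent{\it Proof of Theorems \ref{thm1} and \ref{thm2}}\ \
For $k=-1$ and $s\ge1$, identity \eqref{id} is \eqref{sym}. This proves Theorem \ref{thm1}.

The identities \eqref{id} express the vanishing of all Taylor coefficients of $Z^{-1}L_k(\ka)Z$, except those with $\beta=0$ and $2g-2+n\le0$. In these cases the right side of \eqref{id} is an empty sum, and so is the left side unless $(g,n)$ is $(0,2)$ or $(1,0)$.

For $(g,n)=(0,2)$ the left side is $\delta_{s,0}\delta_{m_1,0}\delta_{m_2,0}(\rho^{k+1}\ka\phi_1,\phi_2)$. It cancels against the third term of \eqref{Lk}.

For $(g,n)=(1,0)$ it is the integral of a class of type $(k+1,q)$ over an algebraic cycle of dimension one. It vanishes unless $k=q=s=0$. The remaining constraint $L_0(1)Z=0$ follows from the standard relation $[L_1(1),L_{-1}(1)]=2L_0(1)$, which holds with the constant chosen in \eqref{Lk} \cite{Ge,JT}.\hfill$\Box$

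\section{Conclusion}\label{sec6}

We have shown that the partition function of a smooth projective variety or orbifold is annihilated by $HT(X)\otimes\C[u]\p_u$, and that the lowest of these constraints hold in the cohomology of $\Mbar_{g,n}$.

Here is the simplest instance with $s=2$. Let $X$ be a K3 surface with symplectic form $\varsigma$, and let $\ka$ be the bivector with $\iota_\ka\varsigma=1$. For $g=n=1$, $\beta=0$ and $\al_1=\varsigma$, identity \eqref{sym} reads
\[\frac{\chi(X)}{24}=\frac12\str(\varsigma\,\iota_\ka).\]
The operator $\varsigma\,\iota_\ka$ is the projection onto $H^{2,0}\oplus H^{2,2}$, so both sides equal $1$.

The first consequence concerns the Frobenius manifold of $X$. Let $S_\tau\in1+\psi^{-1}\mathrm{End}(H)[[\psi^{-1}]]$ be its calibration by two-point descendants, with the conventions of \cite{G1,G2}.

\begin{cor}
The operators $S_\tau\,\psi^s\iota_\ka\,S_\tau^{-1}$ are polynomial in $\psi$. They define an action of $HT(X)$ on the quantum $D$-module of $X$ that commutes with the deformed flat connection, including its component along $\psi$.
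\end{cor}
\begin{prf}
The genus zero invariants define a Lagrangian cone. It is ruled by the spaces $\psi T_\tau$, along which its tangent space is $T_\tau=S_\tau^{-1}H[\psi]$ \cite{G2,Ts}. The genus zero part of $L_{-1}(\ka)Z=0$ says that $\psi^{s-1}\iota_\ka$ is tangent to this cone. Hence $\psi^s\iota_\ka T_\tau\subset T_\tau$, which is the polynomiality.

The calibration transforms the connection into the operators $\p_\tau$ and $\psi\p_\psi+\mu+\rho/\psi$. These commute with $\psi^s\iota_\ka$ by Lemma \ref{lift}.
\end{prf}

For a variety, $HT(X)$ is the Hochschild cohomology. The corollary is what one would expect from the conjectures relating the quantum connection to semiorthogonal decompositions of the derived category \cite{SS}.

The second consequence is an analogue in all genera of the genus zero relation that expresses $\psi_1+\psi_2$ through boundary divisors.

\begin{cor}
Let $X$ be a smooth hypersurface of dimension at least three in projective space whose primitive cohomology has at least three nonzero Hodge components. Let $A$ be any traceless self-adjoint operator on the primitive cohomology, extended by zero. Then for $2g-2+n>0$,
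\[\sum_i\langle\dots,\psi A\al_i,\dots\rangle_{g,\beta}=\frac12\sum_c\langle A\phi_c\otimes\phi^c,\al_1,\dots,\al_n\rangle'_{g,\beta},\]
with any class from $\Mbar_{g,n}$ inserted.
\end{cor}
\begin{prf}
By Griffiths' description of the variation of Hodge structure through the Jacobian ring, there are $\ka,\ka'\in H^1(X,T_X)$ with $\iota_{\ka\ka'}\ne0$. This operator is self-adjoint and nilpotent, and it kills the ambient classes. It satisfies the relation by Theorem \ref{thm1}.

The operators satisfying the relation form a space stable under monodromy. The monodromy group is Zariski dense in the orthogonal or symplectic group \cite{Be}, which acts irreducibly on the traceless self-adjoint operators.
\end{prf}

For an orbifold, Hochschild cohomology also has twisted sectors, which we have not treated. For classifying stacks they correspond to the commuting Virasoro algebras of \cite{JK}, and it is natural to expect that they give constraints in general. The extension to relative invariants and to Landau--Ginzburg models is also left open.

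\begin{thebibliography}{99}\small
\bibitem{AGV} D. Abramovich, T. Graber, A. Vistoli, Gromov--Witten theory of Deligne--Mumford stacks, Amer. J. Math. 130 (2008).
\bibitem{Be} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, Lecture Notes in Math. 1194 (1986).
\bibitem{BF} K. Behrend, B. Fantechi, The intrinsic normal cone, Invent. Math. 128 (1997).
\bibitem{BN} D. Ben-Zvi, D. Nadler, Loop spaces and connections, J. Topol. 5 (2012).
\bibitem{CL} J. Carrell, D. Lieberman, Vector fields and Chern numbers, Math. Ann. 225 (1977).
\bibitem{CKS} Y. Chen, M. Kontsevich, A. Schwarz, Symmetries of WDVV equations, Nucl. Phys. B 730 (2005).
\bibitem{CGT} T. Coates, A. Givental, H.-H. Tseng, Virasoro constraints for toric bundles, arXiv:1508.06282.
\bibitem{DRW} V. Dolgushev, C. Rogers, T. Willwacher, Kontsevich's graph complex, GRT, and the deformation complex of the sheaf of polyvector fields, Ann. of Math. 182 (2015).
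\bibitem{D1} B. Dubrovin, Geometry of 2D topological field theories, Lecture Notes in Math. 1620 (1996).
\bibitem{DZ} B. Dubrovin, Y. Zhang, Normal forms of hierarchies of integrable PDEs, Frobenius manifolds and Gromov--Witten invariants, arXiv:math/0108160.
\bibitem{EHX} T. Eguchi, K. Hori, C.-S. Xiong, Quantum cohomology and Virasoro algebra, Phys. Lett. B 402 (1997).
\bibitem{GR} D. Gaitsgory, N. Rozenblyum, A Study in Derived Algebraic Geometry, Vol. II, AMS, 2017.
\bibitem{Ge} E. Getzler, The Virasoro conjecture for Gromov--Witten invariants, arXiv:math/9812026.
\bibitem{G1} A. Givental, Gromov--Witten invariants and quantization of quadratic Hamiltonians, Mosc. Math. J. 1 (2001).
\bibitem{G2} A. Givental, Symplectic geometry of Frobenius structures, in: Frobenius Manifolds, Vieweg, 2004.
\bibitem{GZZ} S. Guo, Q. Zhang, Y. Zhou, Wall-crossing formula and genus-one Virasoro conjecture for Fano complete intersections, arXiv:2608.29870.
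\bibitem{HL} D. Halpern-Leistner, Derived $\Theta$-stratifications and the $D$-equivalence conjecture, arXiv:2010.01127.
\bibitem{HJ} J. Hu, P. Jin, H.-Z. Ke, J. Lu, H.-H. Tseng, L. Wu, Virasoro constraints for orbifold curves, arXiv:2609.01300.
\bibitem{JK} T. Jarvis, T. Kimura, Orbifold quantum cohomology of the classifying space of a finite group, Contemp. Math. 310 (2002).
\bibitem{JT} Y. Jiang, H.-H. Tseng, On Virasoro constraints for orbifold Gromov--Witten theory, IMRN (2010).
\bibitem{KR} A. Khan, D. Rydh, Virtual Cartier divisors and blow-ups, arXiv:1802.05702.
\bibitem{Ko} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, Comm. Math. Phys. 147 (1992).
\bibitem{Kr} A. Kresch, On the geometry of Deligne--Mumford stacks, Proc. Sympos. Pure Math. 80 (2009).
\bibitem{LXZ} S.-Q. Liu, D. Xu, Y. Zhang, The inversion symmetry of the WDVV equations and tau functions, Physica D 241 (2012).
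\bibitem{LT} X. Liu, G. Tian, Virasoro constraints for quantum cohomology, J. Differential Geom. 50 (1998).
\bibitem{LS} P. Lowrey, T. Sch\"urg, Derived algebraic cobordism, J. Inst. Math. Jussieu 15 (2016).
\bibitem{OP} A. Okounkov, R. Pandharipande, Virasoro constraints for target curves, Invent. Math. 163 (2006).
\bibitem{Ol} M. Olsson, (Log) twisted curves, Compos. Math. 143 (2007).
\bibitem{OA} OpenAI, Virasoro constraints for projective complete intersections; Virasoro constraints under projectivization, preprints (2026), github.com/openai/math.
\bibitem{SS} F. Sanda, Y. Shamoto, An analogue of Dubrovin's conjecture, Ann. Inst. Fourier 70 (2020).
\bibitem{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes, J. Reine Angew. Math. 702 (2015).
\bibitem{Te} C. Teleman, The structure of 2D semi-simple field theories, Invent. Math. 188 (2012).
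\bibitem{Ts} H.-H. Tseng, Orbifold quantum Riemann--Roch, Lefschetz and Serre, Geom. Topol. 14 (2010).
\bibitem{VV} E. Verlinde, H. Verlinde, A solution of two-dimensional topological quantum gravity, Nucl. Phys. B 348 (1991).
\bibitem{Wi} E. Witten, Ground ring of two-dimensional string theory, Nucl. Phys. B 373 (1992).
\bibitem{XZ} D. Xu, Y. Zhang, On symmetries of the WDVV equations, arXiv:1002.0034.
\end{thebibliography}
\end{document}
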